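\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\1}{{\bf 1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\gh}{\hat{\g}}
\newcommand{\Wh}{\widehat{W}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Orb}{\mathbb{O}}
\newcommand{\Lk}{L_k(\g)}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
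\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
\textbf{\Large The quasi-lisse levels of the affine vertex algebra $\Lk$\\
for a simple Lie algebra $\g$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 3ex
\noindent
\begin{small}
\textbf{Abstract:}
The simple affine vertex algebra $\Lk$ is quasi-lisse when its associated variety lies in the nilpotent cone.
We determine all such levels $k$ for every simple Lie algebra $\g$. The noncritical ones are exactly the levels with finitely many irreducible ordinary modules.
We also prove that all ordinary $\Lk$-modules are completely reducible whenever $k+h^\vee$ is a positive rational number.
\end{small}

\section{Introduction}
Let $\g$ be a complex simple Lie algebra with dual Coxeter number $h^\vee$, and let $\Lk$ be its simple affine vertex algebra of level $k$.
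The associated variety $X_k$ of $\Lk$ is a closed invariant cone in $\g$, and $\Lk$ is called \textit{quasi-lisse} if $X_k$ consists of nilpotent elements.
We classify the pairs $(\g,k)$ with this property.
The only open case is $k+h^\vee=p/q$ with coprime positive integers $p$ and $q$.
There we prove that $\Lk$ is quasi-lisse if and only if an explicit nilpotent orbit $\Orb_k$ is distinguished. Table \ref{levels} lists the resulting levels.
For instance, the condition is $p\geq n$ for $\mathfrak{sl}_n$, and it is $p=6$ or $p\geq9$ for $E_8$.

The quasi-lisse condition was introduced in \cite{AK} as a weakening of $C_2$-cofiniteness.
It still implies that there are finitely many irreducible ordinary modules, and that their characters satisfy a modular differential equation.
The algebra $\Lk$ is quasi-lisse at the critical level and at all admissible levels (\cite{Ar3}).
Quasi-lisse levels which are not admissible were discovered in \cite{AM1}. Further examples and non-examples were found by computing singular vectors (\cite{AM2}, \cite{ADFLM}), and more are predicted by four-dimensional field theory (\cite{XY}).
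At a general level it is known that $X_k=\g$ only if the universal affine vertex algebra is simple (\cite{AJM}).

For simply-laced $\g$ and integer $k$, Shan, Yan and Zhao \cite{SYZ} conjectured a formula for $X_k$ in terms of a nilpotent orbit, and related this orbit to a cell of the affine Weyl group.
Their formula predicts that $\Lk$ is quasi-lisse exactly when the orbit is distinguished.
The form of our criterion is thus due to them. So is the idea that cells govern $\Lk$-modules, which also appears in work announced by Dhillon and F{\ae}rgeman.
We prove the prediction in all types and at all rational levels above the critical one.
We do not prove their finer formula for $X_k$.

A related problem is whether the ordinary $\Lk$-modules are completely reducible.
This is known at admissible levels (\cite{Ar4}), at many collapsing levels (\cite{AKMPP}), and in some further families, such as $L_{-1}(\mathfrak{sp}_{2n})$ (\cite{ALY}).
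We prove it for all $k+h^\vee\in\Q_{>0}$.
Hence the ordinary modules form a braided fusion category at every level in Table \ref{levels}.

Our argument has a parallel in Abe's proof of the rationality of $V_L^+$ in \cite{A}.
He moves the problem to an auxiliary free boson algebra, which is not rational but on whose modules the spectra of certain zero modes are explicit.
An unwanted vector is then excluded because its eigenvalue would lie outside the spectrum (\cite[Lemma 4.8]{A}).
In our case the free field algebra contains $\Lk$ instead of being contained in it.
We show that a nonzero semisimple element of $X_k$ forces $\Lk$ to embed in a parabolic Wakimoto module.
Twisting functors move the lowest conformal weight of this module to infinity, and they keep the map nonzero.
If $\Orb_k$ is distinguished, the same functors produce only finitely many irreducible modules from $\Lk$.
The lowest weights of these modules then fall below the spectrum of the target, which is a contradiction.

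For complete reducibility we split extensions of the vacuum module by the argument of \cite[Proposition 5.1]{A}, and use fusion to pass to the other modules.
This last step rests on theorems of Huang \cite{H} and of Etingof and Penneys \cite{EP}.

Section \ref{prel} contains a lemma on ideals of vertex algebras and the facts on cells that we need.
The free field embedding is constructed in Section \ref{free}.
In Section \ref{twist} we apply twisting functors to it, and in Section \ref{cell} we find the cell of the vacuum module.
The classification is completed in Section \ref{class}, and complete reducibility is proved in Section \ref{ext}.
The orbits $\Orb_k$ are computed in the Appendix.

\section{Preliminaries}\label{prel}
For a vertex algebra $A$ we write $Y(a,z)=\sum_n a(n)z^{-n-1}$, and we let $C_2(A)$ be the span of the vectors $a(-2)b$.
The quotient $R_A=A/C_2(A)$ is a Poisson algebra with product $a(-1)b$ and bracket $a(0)b$.
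Its maximal spectrum is the \textit{associated variety} of $A$.

The next lemma is the source of our free field embedding.
Its hypothesis says that the subalgebra $B$ spans the cotangent space at one point of the associated variety.
The proof uses a variant of Li's filtration \cite{Li3}, centered at this point.

\begin{lemma}\label{ideal}
Let $B$ be a vertex subalgebra of $A$, let $R_A\to\C$ be an algebra homomorphism, and let $\m$ be the kernel of the composite $A\to R_A\to\C$.
Suppose that
\begin{equation}\label{unram}
\m=(B\cap\m)+\m(-1)\m+C_2(A).
\end{equation}
If an ideal $J$ of $B$ lies in $\m$, then so does the ideal of $A$ generated by $J$.
\end{lemma}
\begin{proof}
For $n\in\Z$ let $A^n$ be the span of the monomials
\[
a_1(-m_1)\cdots a_r(-m_r)\1,\qquad a_i\in\m,\quad m_i\geq1,\quad\sum_i(2m_i-1)\geq n.
\]
Then $A^n=A$ for $n\leq0$, and $A^1=\m$.
We first claim that
\begin{equation}\label{fil1}
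a(j)A^n\subset A^{n-2j-1}\qquad\hbox{for $a\in\m$ and $j\in\Z$.}
\end{equation}
For $j<0$ this holds by definition.
For $j\geq0$ we use induction on the length of a monomial $b(-m)v$, where $v\in A^{n-2m+1}$. We have
\[
a(j)b(-m)v=b(-m)a(j)v+\sum_{i=0}^{j}\binom{j}{i}(a(i)b)(j-m-i)v.
\]
The first term lies in $A^{n-2j-1}$.
Write $a(i)b=c+\lambda\1$ with $c\in\m$. The term coming from $c$ lies in $A^{n-2j+2i}$.
The scalar contributes only if $j-m-i=-1$, and then $m\leq j+1$ and $v\in A^{n-2j-1}$.
This proves \eqref{fil1}.

By the associativity formula, $(a(-m)c)(j)$ is a sum of multiples of $a(-m-i)c(j+i)$ and $c(j-m-i)a(i)$ with $i\geq0$.
So \eqref{fil1} and induction on the length of a monomial $b$ give
\begin{equation}\label{fil2}
b(j)A^n\subset A^{n+d-2j-2}\qquad\hbox{for $b\in A^d$ and $j\in\Z$.}
\end{equation}

By \eqref{unram}, each $a\in\m$ has the form $b+c$ with $b\in B\cap\m$ and $c\in A^2$.
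By \eqref{fil2}, $c(-m)$ raises the filtration degree by $2m$, which is more than $2m-1$.
Replacing each factor of a monomial in this way, we get $A^n\subset B+A^{n+1}$.
Hence $A=B+A^d$ for every $d$.

The ideal generated by $J$ is spanned by the vectors $a(j)u$ with $a\in A$ and $u\in J$.
Taking $d\geq 2j+3$, we find $a(j)u\in J+A^{d-2j-2}\subset\m$.
\end{proof}

We turn to cells.
Let $\g^\sharp$ be a simple Lie algebra with Weyl group $W$. Let $\cW$ be the semidirect product of $W$ with the root lattice of $\g^\sharp$.
It is an affine Weyl group, and we denote its set of simple reflections by $S$.
With the Kazhdan--Lusztig polynomials $P_{y,z}$ and their inverses $Q_{w,y}$, set
\[
C_z=\sum_{y\leq z}P_{y,z}(1)\,y,\qquad D_w=\sum_{y\geq w}(-1)^{\ell(y)-\ell(w)}Q_{w,y}(1)\,y .
\]
The second sum is formal. We have $\langle D_w,C_z\rangle=\delta_{w,z}$ for the pairing $\langle x,y\rangle=\delta_{x,y}$.
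The left preorder is generated by the relations $w\leq_Lz$ for which $\langle D_w,sC_z\rangle\neq0$ for some $s\in S$.
Its equivalence classes are the \textit{left cells}. Right and two-sided cells are defined similarly.

For a reflection subgroup $W'\subset W$, the product of the positive roots of $W'$ generates an irreducible $W$-module $j_{W'}^W({\rm sgn})$ of polynomials.
We normalize the Springer correspondence so that the regular orbit has the trivial representation.
A nilpotent orbit is \textit{distinguished} if it meets no proper Levi subalgebra.

\begin{theorem}\label{cells}
(1) {\rm(\cite{KL})} If $\ell(xy)=\ell(x)+\ell(y)$, then $xy\leq_Ly$ and $xy\leq_Rx$.
The right descent set is constant on a left cell, and the left descent set is constant on a right cell.

(2) {\rm(\cite{L2})} There is a function ${\bf a}:\cW\to\Z_{\geq0}$ such that ${\bf a}(x)\geq{\bf a}(y)$ whenever $x\leq_Ly$ or $x\leq_Ry$.
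If $x\leq_Ly$ and ${\bf a}(x)={\bf a}(y)$, then $x\sim_Ly$.

(3) {\rm(\cite{L2})} Within a two-sided cell, every left cell meets every right cell. A two-sided cell is finite if one of its left cells is finite.

(4) {\rm(\cite{LX})} Every two-sided cell contains an element with no left descent in $S\cap W$.

(5) {\rm(\cite{L4})} Let $I\subsetneq S$, let $w_I$ be the longest element of $\cW_I=\langle I\rangle$, and let $W'$ be the image of $\cW_I$ in $W$.
Then $j_{W'}^W({\rm sgn})$ is the Springer representation of a nilpotent orbit of $\g^\sharp$ with the trivial local system.
The two-sided cell of $w_I$ is finite if and only if this orbit is distinguished.
\end{theorem}

The second assertion of (3) follows from the first by means of Lusztig's ring with basis $\{t_x\}$, in which $t_zt_y\neq0$ if and only if $z\sim_Ly^{-1}$.
Indeed, let $\Gamma$ be a left cell in the two-sided cell of $z$, and choose $y\in\Gamma$ with $y^{-1}\sim_Lz$.
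Then some $t_x$ with $x\in\Gamma$ occurs in $t_zt_y$. By the cyclic symmetry of the structure constants, $t_{z^{-1}}$ occurs in $t_yt_{x^{-1}}$.
If $\Gamma$ is finite, this leaves finitely many possibilities for $z$.

\section{The vertex algebra $\Lk$ and free fields}\label{free}
Fix a Cartan subalgebra $\h\subset\g$, with root system $\Delta$, positive roots $\Delta^+$, Weyl group $W$ and Weyl vector $\rho$.
We identify $\g$ with $\g^*$ by the invariant form for which long roots have square length $2$.
Let $\cN\subset\g$ be the nilpotent cone and set $\kappa=k+h^\vee$.

The universal affine vertex algebra $V^k(\g)$ has a unique maximal graded ideal $I_k$, and $\Lk=V^k(\g)/I_k$.
We have $R_{V^k(\g)}=\C[\g]$, and $X_k$ is the zero set of the image of $I_k$.
If $\kappa=0$, then $X_k=\cN$ (see \cite{Ar3}). If $\kappa\notin\Q_{\geq0}$, then $I_k=0$ and $X_k=\g$ (\cite{GK}).
\textit{From now on $\kappa=p/q$ with coprime positive integers $p$ and $q$, unless we say otherwise.}

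Let $\gh=\g[t,t^{-1}]\oplus\C K\oplus\C d$. Its Weyl group is $\Wh=W\ltimes Q^\vee$, where $Q^\vee$ is the coroot lattice, and its Weyl vector is $\hat\rho=\rho+h^\vee\Lambda_0$.
We write $L[\eta]$ for the irreducible $\gh$-module of highest weight $\eta-\hat\rho$.
Thus $\Lk=L[\eta_0]$ with $\eta_0=\rho+\kappa\Lambda_0$, where $d$ acts as minus the conformal weight.
The \textit{numerator} of a module $M$ in the Bernstein--Gelfand--Gelfand category is
\[
\nu(M)=e^{\hat\rho}\prod_{\beta>0}(1-e^{-\beta})^{{\rm mult}\,\beta}\ch M .
\]
It is known that $\nu(L[\eta])$ is $e^\eta$ plus lower terms supported on $\Wh\eta$ (see \eqref{KT}).

Let $\cO$ be the subcategory of modules whose irreducible subquotients have the form $L[\eta]$ with $\eta\in\Wh\eta_0$.
Since $\kappa>0$, the orbit $\Wh\eta_0$ lies below finitely many weights.
By triangularity, $M$ belongs to $\cO$ if and only if $\nu(M)$ is supported on this orbit. Moreover, every formal sum supported on the orbit has a unique expansion in the $\nu(L[\eta])$.
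The group $\Wh$ acts on these formal sums.

We recall the parabolic Wakimoto realization of Feigin and Frenkel from \cite[Section 6.3]{F}.
Let $\lv\oplus\uu$ be a standard parabolic subalgebra, and let $\Delta_\uu$ be the set of roots of its nilradical $\uu$.
Let $V(\lv)$ be the tensor product of the following algebras:
the Heisenberg vertex algebra on the center of $\lv$, with form $\kappa(\,,)$;
and the universal affine vertex algebras of the simple factors of $\lv$, at the levels which exceed the critical ones by the restriction of $\kappa(\,,)$.
We write $L(\lv)$ for its unique simple quotient.

Let $\cA$ be the $\beta\gamma$-system with generators $\beta_\alpha,\gamma_\alpha$ $(\alpha\in\Delta_\uu)$. They have conformal weights $1,0$ and $\h$-weights $\alpha,-\alpha$.
There is a homomorphism
\[
\phi:V^k(\g)\to\cA\otimes V(\lv)
\]
which preserves both gradings and satisfies
\begin{align}
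\phi(e_\alpha)&=\beta_\alpha+\sum_{{\rm ht}\,\alpha'>{\rm ht}\,\alpha}P_{\alpha\alpha'}(\gamma)\beta_{\alpha'}&&(\alpha\in\Delta_\uu),\label{wak1}\\
\phi(x)&=x+\sum_{\alpha}P_{x\alpha}(\gamma)\beta_\alpha&&(x\in\lv).\label{wak2}
\end{align}
Here the coefficients are polynomials without constant term. We set
\[
F_\lv=\cA\otimes L(\lv),
\]
and we let $\Wh_\lv\subset\Wh$ be the affine Weyl group of $[\lv,\lv]$.

\begin{lemma}\label{fock}
The $\gh$-module $F_\lv$ belongs to $\cO$, and $\nu(F_\lv)$ is supported on weights $\eta\in\Wh_\lv\eta_0$ with $\eta(d)\leq0$.
Moreover, $F_\lv$ is free over $U(t^{-1}\uu[t^{-1}])$.
\end{lemma}
\begin{proof}
The character of $\cA$ is
\[
\prod_{\alpha\in\Delta_\uu}\ \prod_{n\geq1}(1-e^{\alpha-n\delta})^{-1}(1-e^{-\alpha-(n-1)\delta})^{-1}.
\]
Together with the Heisenberg character, it cancels all factors of the denominator of $\gh$ except those of the affinizations of the simple factors of $\lv$.
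What remains is, up to a shift, the product of the numerators of their simple vacuum modules.
This proves the first assertion, because $\rho$ restricts to the Weyl vector of each factor.

Filter $\cA$ by the degree in the modes of the $\beta_\alpha$. The associated graded space is the polynomial ring in the $\beta_\alpha(-n)$ and $\gamma_\alpha(-n)$ with $n\geq1$.
By \eqref{wak1}, the symbol of $e_\alpha(-n)$ is multiplication by $\beta_\alpha(-n)$ plus a combination of the $\beta_{\alpha'}(-m)$ of greater height, with coefficients depending only on the modes of the $\gamma$'s.
This is a triangular change of variables. Freeness now follows from the Poincar\'e--Birkhoff--Witt theorem.
\end{proof}

\begin{proposition}\label{embed}
If $X_k\not\subset\cN$, then $\phi$ induces an embedding $\Lk\to F_\lv$ for some standard Levi subalgebra $\lv\neq\g$.
\end{proposition}
\begin{proof}
The closure of an adjoint orbit contains the semisimple parts of its elements. So $X_k$ contains a semisimple element $s\neq0$.
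After conjugation its centralizer $\lv$ is a standard Levi subalgebra. Then $(s,\alpha^\vee)\neq0$ for all $\alpha\in\Delta_\uu$.

Put $A=\cA\otimes V(\lv)$, so that $R_A=\C[\beta,\gamma]\otimes\C[\lv]$. Let $\m\subset A$ be the kernel of evaluation at the point $(0,0,s)$.
This point is fixed by the maximal torus, so by \eqref{wak2} its image in $\g$ is $s$.
Since $s\in X_k$, we have $\phi(I_k)\subset\m$.

The cotangent space at $(0,0,s)$ is spanned by the classes of $\beta_\alpha$, $\gamma_\alpha$ and $x-(s,x)\1$ with $x\in\lv$.
By \eqref{wak1} and \eqref{wak2}, those of the first and third kinds come from the image of $\phi$.
The class of $\phi(e_{-\alpha})$ has $\h$-weight $-\alpha$, so it equals $c_\alpha\gamma_\alpha$ for some $c_\alpha\in\C$.
Evaluating the relation $\{e_\alpha,e_{-\alpha}\}=\alpha^\vee$ at our point gives $c_\alpha=\pm(s,\alpha^\vee)\neq0$.
Thus $B=\phi(V^k(\g))$ satisfies \eqref{unram}.

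By Lemma \ref{ideal}, $\phi(I_k)$ generates a proper ideal of $A$.
The module $\cA$ is irreducible over itself and has only scalar endomorphisms. Hence this ideal has the form $\cA\otimes J$ with a proper ideal $J$ of $V(\lv)$.
So $I_k$ maps to zero in $F_\lv$.
\end{proof}

\section{The functors $T_i$ and the spectrum of $d$}\label{twist}
In this section we use Arkhipov's twisting functors (\cite{Ark}, \cite{AS}).
Their relation to Wakimoto modules is well known (see \cite{Ar1}). We prove the few properties that we need.

Let $\alpha_i$ be a simple root of $\gh$, with reflection $s_i$ and Chevalley generator $f_i\in\gh_{-\alpha_i}$.
Since $\ad f_i$ is locally nilpotent, every $\gh$-module $M$ has an Ore localization $M[f_i^{-1}]$.
Let $T_iM$ be the cokernel of $M\to M[f_i^{-1}]$, twisted by the standard automorphism of $\gh$ which lifts $s_i$.
The functor $T_i$ is right exact.

On an irreducible module $L$ in $\cO$, the operator $f_i$ is either injective or locally nilpotent.
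In the second case $T_iL=0$ and $s_i\nu(L)=-\nu(L)$.

\begin{lemma}\label{T}
Let $M\in\cO$, and suppose that $f_i$ acts injectively on $M$.

(1) We have $T_iM\in\cO$ and $\nu(T_iM)=s_i\nu(M)$.

(2) If a homomorphism $\psi:N\to M$ is nonzero, then so is $T_i\psi$.

(3) If $M$ is an $\Lk$-module, then so is $T_iM$.
\end{lemma}
\begin{proof}
Write $f=f_i$ and $\alpha=\alpha_i$.
The weights of $M$ are bounded above. Hence $M$ is a free graded $\C[f]$-module and $\bigcap_nf^nM=0$.

(1) Let $R'$ be the denominator of $\gh$ with the factor $1-e^{-\alpha}$ removed. Then $\ch(M/fM)=\nu(M)e^{-\hat\rho}/R'$.
The series $1/R'$ is $s_i$-invariant and has finite support on each $\alpha$-string.
The orbit $\Wh\eta_0$ is bounded above and meets each $\alpha$-string in at most two points.
So $M/fM$ has finitely many weights on each $\alpha$-string, and
\[
\ch T_iM=s_i\Big(\frac{\nu(M)e^{-\hat\rho}}{R'}\sum_{n\geq1}e^{n\alpha}\Big)=\frac{s_i\nu(M)\,e^{-\hat\rho}}{R'}\sum_{n\geq0}e^{-n\alpha}.
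\]

(2) If $\psi(v)\neq0$, choose $n$ with $\psi(v)\notin f^nM$. Then $T_i\psi$ does not kill the class of $f^{-n}v$.

(3) Moving $x(m)$ past $f^{-n}$ produces only the operators $(\ad f)^jx(m)$, with $j$ bounded independently of $m$.
So $M[f^{-1}]$ is a smooth module, that is, a weak $V^k(\g)$-module.
Let $\mathcal I$ be the span of the modes of elements of $I_k$ acting on it.

We have $f=y(m)$ for a root vector $y\in\g$. By the commutator formula, $\ad f$ preserves $\mathcal I$.
It is locally nilpotent there, because the operators $y(j)$ with $j\geq0$ shift the $\h$-weight by a fixed root and do not raise the conformal weight.
If $a\in\mathcal I$ and $(\ad f)^ca=0$, then
\[
f^{n+c}a=\sum_{j<c}\binom{n+c}{j}(\ad f)^j(a)\,f^{n+c-j}
\]
kills $f^{-n}M$. Since $f$ is invertible, $M[f^{-1}]$ is an $\Lk$-module.
Finally, the lift of $s_i$ is composed of an automorphism of $\g$ and a spectral flow. Both preserve the class of weak $\Lk$-modules (\cite{Li2}).
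\end{proof}

For $w\in\Wh$ let $\n_w$ be the sum of the root spaces $\gh_{-\beta}$ with $\beta>0$ and $w\beta<0$.
We choose a reduced expression $w=s_{i_m}\cdots s_{i_1}$ and set $T_w=T_{i_m}\cdots T_{i_1}$.

\begin{lemma}\label{Tw}
Let $M\in\cO$ be free over $U(\n_w)$. Then $T_wM\in\cO$ and $\nu(T_wM)=w\nu(M)$.
Moreover, $T_w\psi\neq0$ for every nonzero $\psi:N\to M$.
\end{lemma}
\begin{proof}
Put $i=i_1$. Then $\n_w=\C f_i\oplus\n'$, where $\n'$ is the ideal spanned by the other root spaces. The lift of $s_i$ maps $\n'$ onto $\n_{ws_i}$.
The operator $f_i$ is injective on $M$. As a $U(\n')$-module, $M[f_i^{-1}]/M$ is a direct sum of copies of $U(\n')\otimes(\C[f_i^{\pm1}]/\C[f_i])$.
So $T_iM$ is free over $U(\n_{ws_i})$, and we conclude by Lemma \ref{T} and induction on $m$.
\end{proof}

We call a set of irreducible modules in $\cO$ \textit{stable} if their numerators span a $\Wh$-invariant space.
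We can now carry out the comparison of spectra described in the Introduction.

\begin{theorem}\label{spectrum}
If $\Lk$ belongs to a finite stable set, then $\Lk$ is quasi-lisse.
\end{theorem}
\begin{proof}
Let $\cS$ be such a set and let $L\in\cS$.
By Lemma \ref{T} (1), the character of $T_iL$ is a linear combination of characters of modules in $\cS$.
So $T_iL$ has finite length, with composition factors in $\cS$.
By right exactness the same is true of $T_w\Lk$ for every $w\in\Wh$.

Suppose that $X_k\not\subset\cN$, and let $\psi:\Lk\to F_\lv$ be the embedding of Proposition \ref{embed}.
Choose $\mu\in Q^\vee$ orthogonal to the roots of $\lv$ and positive on $\Delta_\uu$. It is nonzero because $\lv\neq\g$.
Let $w$ be the translation by $-\mu$.
Since $w(\alpha+n\delta)=\alpha+(n+(\alpha,\mu))\delta$, the algebra $\n_w$ is spanned by the $e_\alpha(-n)$ with $\alpha\in\Delta_\uu$ and $1\leq n\leq(\alpha,\mu)$.
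By Lemma \ref{fock}, $F_\lv$ is free over $U(\n_w)$.
Hence $T_w\psi\neq0$ by Lemma \ref{Tw}, and some $L[\zeta]\in\cS$ is a subquotient of $T_wF_\lv$.

Every $\eta$ in the support of $\nu(F_\lv)$ satisfies $(\eta,\mu)=(\rho,\mu)$ and $\eta(d)\leq0$. Therefore
\[
(w\eta)(d)=\eta(d)+(\eta,\mu)-\frac{\kappa}{2}(\mu,\mu)\leq(\rho,\mu)-\frac{\kappa}{2}(\mu,\mu).
\]
Since $\nu(T_wF_\lv)=w\nu(F_\lv)$, the right side bounds every eigenvalue of $d$ on $T_wF_\lv$ from above. In particular it bounds $\zeta(d)$.
Now replace $\mu$ by its positive multiples. The bound tends to $-\infty$ because $\kappa>0$, whereas $\zeta$ ranges over a finite set.
This is a contradiction.
\end{proof}

\section{The left cell of the vacuum module}\label{cell}
Let $\widehat\Delta_k$ be the set of real roots $\beta$ of $\gh$ with $(\eta_0,\beta^\vee)\in\Z$, and let $\widehat\Delta_k^+$ be its positive part.
The reflections in these roots generate a Coxeter group $(\cW,S)$ of finite index in $\Wh$. The set $S$ contains the simple reflections of $W$.

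Let $r^\vee$ be the lacing number of $\g$, and let $Q$ be its root lattice.
If $(q,r^\vee)=1$, then $\cW=W\ltimes qQ^\vee$, and we let $\g^\sharp$ be the Langlands dual of $\g$.
Otherwise $\cW=W\ltimes qQ$, and we set $\g^\sharp=\g$.
In both cases Theorem \ref{cells} applies to $\cW$ and $\g^\sharp$.

Since $\kappa>0$, there is $\xi\in\cW\eta_0$ with $(\xi,\beta)\geq0$ for all $\beta\in\widehat\Delta_k^+$.
Its stabilizer in $\cW$ is a finite parabolic subgroup $\cW_I$.
We call $w\in\cW$ \textit{long} if it is the longest element of $w\cW_I$.
For such $w$, the character formula of Kashiwara and Tanisaki \cite[Theorem 1.1]{KT} reads
\begin{equation}\label{KT}
\nu(L[w\xi])=D_we^{\xi}.
\end{equation}
The same formula holds for every rational weight of positive level which is dominant for its own integral root system.

Let $\Gamma$ be the left cell of $w_I$.
By Theorem \ref{cells} (1), every element of $\Gamma$ is long, and every long element $z$ satisfies $z\leq_Lw_I$.

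\begin{lemma}\label{action}
For $w\in\Gamma$ and $s\in S$ we have
\[
s\,\nu(L[w\xi])=\sum_{z\in\Gamma}\langle D_w,sC_z\rangle\,\nu(L[z\xi]).
\]
\end{lemma}
\begin{proof}
We apply $sD_w=\sum_z\langle D_w,sC_z\rangle D_z$ to $e^\xi$.
If $z$ is not long, choose $u\in I$ with $zu>z$.
For any $y$, the element $C_y(1+u)$ is a combination of the $C_x$ with $xu<x$. Hence $D_z(1+u)=0$, and so $D_ze^\xi=0$.
If $z$ is long and its coefficient is nonzero, then $w\leq_Lz\leq_Lw_I$, so $z\in\Gamma$.
\end{proof}

\begin{lemma}\label{vacuum}
The long element $v$ with $v\xi=\eta_0$ belongs to $\Gamma$.
\end{lemma}
\begin{proof}
For a long element $w$ we have
\[
N(w):=\{\,\beta\in\widehat\Delta_k^+\mid w^{-1}\beta<0\,\}=\{\,\beta\in\widehat\Delta_k^+\mid(w\xi,\beta)\leq0\,\}.
\]
By Theorem \ref{cells} (1), (3) and (4), there is $y\in\Gamma$ with no left descent in $S\cap W$.
So $(y\xi,\alpha^\vee)$ is a positive integer for each simple root $\alpha$ of $\g$. Hence $(y\xi,\alpha)\geq(\rho,\alpha)$ for all $\alpha\in\Delta^+$.

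Any $\beta\in N(v)$ has the form $-\alpha+n\delta$ with $\alpha\in\Delta^+$, and then
\[
(y\xi,\beta)=n\kappa-(y\xi,\alpha)\leq n\kappa-(\rho,\alpha)=(\eta_0,\beta)\leq0.
\]
Thus $N(v)\subset N(y)$. This means that $\ell(y)=\ell(v)+\ell(v^{-1}y)$, so $y\leq_Rv$.
Since $v\leq_Lw_I$, we obtain
\[
{\bf a}(w_I)={\bf a}(y)\geq{\bf a}(v)\geq{\bf a}(w_I).
\]
Theorem \ref{cells} (2) now gives $v\sim_Lw_I$.
\end{proof}

\begin{proposition}\label{finite}
(1) If $\Gamma$ is finite, then $\Lk$ belongs to a finite stable set.

(2) If only finitely many irreducible modules in $\cO$ are $\Lk$-modules, then $\Gamma$ is finite.
\end{proposition}
\begin{proof}
(1) By Lemma \ref{action}, the span of the $\nu(L[w\xi])$ with $w\in\Gamma$ is $\cW$-invariant.
Choose an element $x$ of minimal length in each of the finitely many cosets in $\Wh/\cW$.
Then $x\widehat\Delta_k^+$ consists of positive roots. So $x\xi$ is dominant for its integral root system, and conjugation by $x$ identifies the two integral Coxeter systems.
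By \eqref{KT} for $\xi$ and for $x\xi$, we have $x\nu(L[w\xi])=\nu(L[xw\xi])$.
Hence the modules $L[xw\xi]$ form a finite stable set. It contains $\Lk$ by Lemma \ref{vacuum}.

(2) Let $\cS$ be the finite set of irreducible $\Lk$-modules in $\cO$. It is stable by Lemma \ref{T} (1) and (3).
Let $w,z\in\Gamma$, and suppose that $L[w\xi]\in\cS$ and $\langle D_w,sC_z\rangle\neq0$ for some $s\in S$.
Then $L[z\xi]\in\cS$, by Lemma \ref{action} and the uniqueness of expansions in numerators.
Every element of the left cell $\Gamma$ is reached from $v$ by such steps. So $z\mapsto L[z\xi]$ is an injection of $\Gamma$ into $\cS$.
\end{proof}

\section{Classification of the quasi-lisse levels}\label{class}
Set
\[
\Phi_k=\{\,\alpha\in\Delta\mid(\rho,\alpha)\in\kappa\Z\,\}.
\]
The stabilizer of $\eta_0$ in $\cW$ is generated by reflections and is conjugate to $\cW_I$. Its image in $W$ is the reflection group $W(\Phi_k)$.
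We let $\Orb_k\subset\g^\sharp$ be the nilpotent orbit with Springer representation $j_{W(\Phi_k)}^W({\rm sgn})$.

By an \textit{ordinary} module we mean a weak module which is the sum of finite-dimensional generalized eigenspaces of $L(0)$, with eigenvalues bounded below in each coset of $\Z$.
The irreducible ordinary $\Lk$-modules are the irreducible highest weight $\Lk$-modules whose highest $\h$-weight is dominant integral.

\begin{theorem}\label{main}
Let $k+h^\vee\in\Q_{>0}$. The following conditions are equivalent.

(1) $\Lk$ is quasi-lisse.

(2) $\Lk$ has finitely many irreducible highest weight modules.

(3) $\Lk$ has finitely many irreducible ordinary modules.

(4) The orbit $\Orb_k$ is distinguished.
\end{theorem}
\begin{proof}
The implication $(1)\Rightarrow(2)$ is standard.
Zhu's algebra of $\Lk$ is a quotient of $U(\g)$, and its associated graded algebra is a quotient of $R_{\Lk}$.
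If $X_k\subset\cN$, the center of $U(\g)$ therefore has finite-dimensional image in Zhu's algebra. This leaves finitely many highest weights.
Clearly (2) implies (3).

Suppose that (1) fails, so that $\Lk$ embeds in $F_\lv$ with $\lv\neq\g$.
Let $\lambda\in\h^*$ be orthogonal to the roots of $\lv$, and replace the Heisenberg factor of $F_\lv$ by its Fock module of weight $\lambda$.
We obtain an $\Lk$-module with a highest weight vector of $\h$-weight $\lambda$.
Infinitely many such $\lambda$ are dominant integral, so (3) fails.

Finally, (4) is equivalent to the finiteness of $\Gamma$ by Theorem \ref{cells} (3) and (5).
A weight in $\Wh\eta_0$ is determined by its restriction to $\h$. So $(2)\Rightarrow(4)$ follows from Proposition \ref{finite} (2).
The implication $(4)\Rightarrow(1)$ follows from Proposition \ref{finite} (1) and Theorem \ref{spectrum}.
\end{proof}

\begin{table}[ht]
\begin{center}
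\begin{tabular}{|c|l|l|}\hline
$\g$&$(q,r^\vee)=1$&$(q,r^\vee)\neq1$\\ \hline
$A_{n-1}$&$p\geq n$&\\
$B_n$&$p>n$, or $p$ odd with $3p\geq2n+3$&$p>n,\ p\neq2n-1$\\
$C_n$&$2p\geq n+2,\ p\neq n$&$p\geq n+2$\\
$D_n$&$p>n$, or $p$ even with $3p\geq2n+2,\ p\neq n-1$&\\
$E_6$&$p\geq6,\ p\neq8$&\\
$E_7$&$p\geq6,\ p\neq7,9$&\\
$E_8$&$p\geq6,\ p\neq7,8$&\\
$F_4$&$p\geq3,\ p\neq4$&$p\geq5$\\
$G_2$&$p\geq2$&$p\geq4$\\ \hline
\end{tabular}
\end{center}
\caption{The noncritical quasi-lisse levels $k=-h^\vee+p/q$}\label{levels}
\end{table}

Condition (4) is evaluated in the Appendix.
With the two cases recalled at the start of Section \ref{free}, this gives the classification.

\begin{theorem}\label{list}
Let $\g$ be a simple Lie algebra and let $k\in\C$.
Then $\Lk$ is quasi-lisse if and only if either $k=-h^\vee$, or $k=-h^\vee+p/q$ with coprime positive integers $p$ and $q$ as in Table \ref{levels}.
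\end{theorem}

In particular, $L_k(\mathfrak{sl}_n)$ is quasi-lisse only at the critical and the admissible levels.
The other types give $C_2$-cofinite vertex operator algebras at infinitely many levels that are not admissible.

\begin{corollary}
Let $p$ and $q$ be as in Table \ref{levels}. Suppose that $(q,r^\vee)=1$ and that $q$ is at least the Coxeter number of $\g$.
Then $X_k=\cN$, and the simple principal $W$-algebra of $\g$ at level $k$ is $C_2$-cofinite.
\end{corollary}
\begin{proof}
No root $-\alpha+n\delta$ with $\alpha\in\Delta^+$ and $1\leq n\leq{\rm ht}\,\alpha$ lies in $\widehat\Delta_k$.
Under this condition the Drinfeld--Sokolov reduction of $\Lk$ is the simple principal $W$-algebra (\cite[Section 8]{Ar2}).
Its associated variety is the intersection of $X_k$ with the Kostant slice (\cite{Ar3}).
This intersection is nonempty and $X_k\subset\cN$. So it consists of one regular nilpotent element, and both assertions follow.
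\end{proof}

\section{Complete reducibility of ordinary modules}\label{ext}
In this section $\kappa$ is any positive rational number.
For an ordinary $\Lk$-module $M$ we have $C_1(M)=t^{-1}\g[t^{-1}]M$, and we set $E(M)=M/C_1(M)$.
This $\g$-module is finite-dimensional if and only if $M$ is finitely generated.
Let $\cC$ be the category of such $M$. It is closed under direct summands and has finite-dimensional morphism spaces.

\begin{theorem}\label{tensor}
(1) {\rm(\cite{H})} The $C_1$-cofinite ordinary modules of a vertex operator algebra form a braided monoidal category. Its product $\boxtimes$ is the $P(1)$-tensor product, which represents logarithmic intertwining operators.

(2) {\rm(\cite{EP})} Consider a Cauchy complete $\C$-linear braided category with finite-dimensional morphism spaces, whose unit object has only scalar endomorphisms.
Let $X$ be an indecomposable object. Suppose that the unit object is a direct summand of $Y\otimes X$ for some $Y$, and that $\dim\End(X^{\otimes n})<n!$ for some $n$.
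Then $X$ is rigid.
\end{theorem}

We verify the two hypotheses in (2) for irreducible modules.

\begin{lemma}\label{split}
The weights of an ordinary module are nonnegative real numbers. Every surjection $M\to\Lk$ of ordinary modules splits.
\end{lemma}
\begin{proof}
On vectors killed by $t\g[t]$, the operator $L(0)$ is $1/2\kappa$ times the Casimir operator of $\g$.
Applying this to the lowest weight in each coset of $\Z$ gives the first assertion.
It follows that the generalized weight space of weight zero is killed by $t\g[t]$, and hence also by $\g$.
So a preimage $u$ of $\1$ in this space satisfies $L(-1)u=0$.
By \cite{Li1}, the map $a\mapsto a(-1)u$ is then a module homomorphism, and it is a splitting.
\end{proof}

\begin{lemma}\label{growth}
For $X\in\cC$, the number $\dim\End(X^{\boxtimes n})$ grows at most exponentially in $n$.
\end{lemma}
\begin{proof}
We identify each $E(M)$ with a graded $\g$-invariant complement of $C_1(M)$. Then $M=U(t^{-1}\g[t^{-1}])E(M)$.

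Let $\mathcal Y$ be the universal intertwining operator for $M_1\boxtimes M_2$.
By the construction of the $P(1)$-tensor product, a functional $\theta\in E(M_1\boxtimes M_2)^*$ is determined by the bilinear form $\langle\theta,\mathcal Y(u,1)v\rangle$.
This form is invariant under $x\otimes t^{-m}$ and $x\otimes(t-1)^{-m}$ for $x\in\g$ and $m\geq1$.
These relations trade a negative mode on one argument for nonnegative modes on the other, which lowers the total weight.
So the form is determined by its restriction to $E(M_1)\otimes E(M_2)$. Restriction commutes with the action of $\g$.

By induction, $E=E(X^{\boxtimes n})$ is a quotient of the $\g$-module $E(X)^{\otimes n}$.
Since $L(0)$ acts on $X^{\boxtimes n}/C_1(X^{\boxtimes n})$ as $1/2\kappa$ times the Casimir operator, the weights of $E$ lie in $[0,cn^2]$ for a constant $c$.
The part of $U(t^{-1}\g[t^{-1}])$ of degree at most $cn^2$ has dimension $e^{O(n)}$, by the usual bound for colored partitions.
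So the part of $X^{\boxtimes n}$ of weight at most $cn^2$ also has dimension $e^{O(n)}$.
An endomorphism is determined by its restriction to this part.
\end{proof}

\begin{theorem}\label{semisimple}
Let $k+h^\vee\in\Q_{>0}$. Then every ordinary $\Lk$-module is completely reducible, and $\cC$ is rigid.
It is a braided fusion category if and only if $k$ occurs in Table \ref{levels}.
\end{theorem}
\begin{proof}
Let $X$ be an irreducible ordinary module, with contragredient $X'$. Both belong to $\cC$.
Since $\Lk$ is simple and self-contragredient, the symmetries of intertwining operators give a surjection $X'\boxtimes X\to\Lk$.
It splits by Lemma \ref{split}. By Lemma \ref{growth} and Theorem \ref{tensor}, $X$ has a dual $X^*$.

Therefore $\Hom(X,M)\cong\Hom(\Lk,M\boxtimes X^*)$ for $M\in\cC$.
By the proof of Lemma \ref{split}, the right side is the weight zero space of $M\boxtimes X^*$.
The functor $-\boxtimes X^*$ preserves surjections, so every surjection onto $X$ in $\cC$ splits.

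Now let $M$ be any ordinary module, and let $M_0$ be the sum of its irreducible submodules.
If $M\neq M_0$, choose a finitely generated submodule $N\not\subset M_0$ and an irreducible quotient $X$ of $N/(N\cap M_0)$.
A splitting of $N\to X$ gives an irreducible submodule which is not contained in $M_0$, and this is impossible.
The last assertion follows from Theorems \ref{main} and \ref{list}.
\end{proof}

\begin{remark}
Table \ref{levels} agrees with the following known cases.
It contains the levels $k=-h^\vee/6-1$ for $D_4,E_6,E_7,E_8$ (\cite{AM1}), and $k=-2$ for $G_2$ and $B_3$ (\cite{ADFLM}).
It contains $k=2-n$ for $D_n$ exactly when $n$ is even (\cite{AM2}).
It excludes $L_{-4}(E_6)$ and $L_{-1}(\mathfrak{sp}_{2n})$, which have infinitely many irreducible ordinary modules (\cite{AKMPP}, \cite{ALY}).
\end{remark}

\section{Appendix}
Here we determine when $\Orb_k$ is distinguished. The calculation is routine, and related ones appear in \cite{SYZ}.
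We use the tables and the rules for partitions in \cite{Ca} and \cite{CM}, together with two facts.
First, $\dim\Orb_k=|\Delta|-|\Phi_k|$.
Second, truncated induction is transitive, and for parabolic subgroups it corresponds to induction of orbits (\cite{LS}).
In particular, $\Orb_k$ is a Richardson orbit if $W(\Phi_k)$ is parabolic.

If $(q,r^\vee)=1$, a root $\alpha$ lies in $\Phi_k$ if and only if $(\rho,\alpha)\in p\Z$. Otherwise the condition is $(\rho,\alpha^\vee)\in p\Z$.

\medskip\noindent
\textit{Classical types.}
In type $A_{n-1}$ the partition of $\Orb_k$ is $(p,\ldots,p,r)$ with $0\leq r<p$. It is distinguished if and only if $p\geq n$.

In the other types let $\rho=(\rho_1,\ldots,\rho_n)$ in the usual coordinates.
Put $P=2p$ for $C_n$ with $q$ odd, and $P=p$ otherwise. Sort the $2n$ numbers $\pm\rho_i$ into classes modulo $P$.
Two distinct opposite classes of size $m$ contribute a factor $S_m$ to $W(\Phi_k)$.
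A self-opposite class of size $2a$ contributes $W(D_a)$ in type $D_n$ and in type $B_n$ with $q$ odd. In the remaining cases it contributes $W(B_a)$.

The self-opposite factors by themselves give the zero orbit, except in the following cases, where $a\geq b\geq1$:
\begin{align*}
W(D_a)&:\quad(2,1^{2a-2})\ \hbox{ in }\mathfrak{sp}_{2a},\\
W(B_a)\times W(B_b)&:\quad(2^{2b},1^{2a-2b+1})\ \hbox{ in }\mathfrak{so}_{2a+2b+1},\\
W(D_a)\times W(D_b)&:\quad(3,2^{2b-2},1^{2a-2b+1})\ \hbox{ in }\mathfrak{so}_{2a+2b}.
\end{align*}
Each factor $S_m$ then adds $2$ to the first $m$ parts, followed by a collapse.
The numbers $\pm\rho_i$ are consecutive, apart from a missing or repeated zero.
It follows that $\Orb_k$ is the $\g^\sharp$-collapse of
\[
(P+\epsilon,P,\ldots,P,r),\qquad 0\leq r<P,
\]
and that it is regular if $P+\epsilon$ is at least the size of the partition.
Here $\epsilon=1$ for $B_n$ with $p$ and $q$ odd and for $D_n$ with $p$ even, and $\epsilon=0$ otherwise.

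An orbit is distinguished if and only if its parts are distinct.
The orbits $\Orb_k$ which are not regular and do not repeat the part $P$ are among the following:
\begin{center}
\begin{tabular}{|l|l|}\hline
$B_n$, $q$ odd, $p$ even&$(p,2n-p)$\\
$B_n$, $q$ odd, $p$ odd&$(p+1,2n-p-1)$, \ $(p+1,p-1,2n-2p)$\\
$B_n$, $q$ even&$(p,2n-p,1)$\\
$C_n$, $q$ odd&$(2p-1,2n+1-2p,1)$\\
$C_n$, $q$ even&$(p-1,2n-p+1)$\\
$D_n$, $p$ odd&$(p,2n-p)$\\
$D_n$, $p$ even&$(p+1,2n-p-1)$, \ $(p+1,p-1,2n-2p-1,1)$\\ \hline
\end{tabular}
\end{center}
Requiring strictly decreasing parts gives the rows $B_n$, $C_n$ and $D_n$ of Table \ref{levels}.

\medskip\noindent
\textit{Exceptional types.}
Put $a=|\Phi_k|/2$, which is half the codimension of $\Orb_k$ in the nilpotent cone.
For $G_2$, $F_4$ and $E_6$, an orbit is distinguished exactly when $a$ lies in $\{0,1\}$, $\{0,1,2,4\}$ and $\{0,1,3\}$ respectively.
Counting roots gives the following values of $a$. A dash marks a value of $p$ which is not coprime to $q$, and $a=0$ for $p\geq12$.
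\begin{center}
\begin{tabular}{|l|ccccccccccc|}\hline
$p$&1&2&3&4&5&6&7&8&9&10&11\\ \hline
$G_2$, $3\nmid q$&3&1&1&0&0&0&0&0&0&0&0\\
$G_2$, $3\mid q$&6&2&--&1&1&--&0&0&--&0&0\\
$F_4$, $q$ odd&16&7&4&3&2&1&1&1&0&0&0\\
$F_4$, $q$ even&24&--&6&--&4&--&2&--&1&--&1\\
$E_6$&36&16&9&7&5&3&3&2&1&1&1\\ \hline
\end{tabular}
\end{center}

A distinguished orbit of $E_7$ has $a\in\{0,1,2,3,5,7\}$. This excludes $p\leq5$, where $a\geq10$, and $p=7,9$, where $a=6,4$.
A distinguished orbit of $E_8$ has $a\in\{0,\ldots,8,10,16\}$. This excludes $p\leq5$, where $a\geq20$, and $p=7,8$, where $a=14,11$.

If $p$ is at least the Coxeter number, then $\Phi_k$ is empty and $\Orb_k$ is regular.
In the remaining cases the roots of height $p$ form a base of $\Phi_k$. This system is conjugate to the one spanned by the nodes labeled $0$ in the weighted Dynkin diagram of the distinguished orbit below.
That orbit is even, so it is the Richardson orbit $\Orb_k$.
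\begin{center}
\begin{tabular}{|c|c|c||c|c|c|}\hline
$p$&$\Phi_k$&$\Orb_k$&$p$&$\Phi_k$&$\Orb_k$\\ \hline
6&$2A_2+A_1$&$E_7(a_5)$&10, 11&$2A_2+2A_1$&$E_8(a_6)$\\
8&$A_2+2A_1$&$E_7(a_4)$&12, 13&$A_2+3A_1$&$E_8(a_5)$\\
10, 11&$(3A_1)'$&$E_7(a_3)$&14&$A_2+2A_1$&$E_8(b_4)$\\
12, 13&$2A_1$&$E_7(a_2)$&15--17&$4A_1$&$E_8(a_4)$\\
14--17&$A_1$&$E_7(a_1)$&18, 19&$3A_1$&$E_8(a_3)$\\ \cline{1-3}
6&$A_4+A_3$&$E_8(a_7)$&20--23&$2A_1$&$E_8(a_2)$\\
9&$A_3+A_2+A_1$&$E_8(b_6)$&24--29&$A_1$&$E_8(a_1)$\\ \hline
\end{tabular}
\end{center}

\end{document}
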